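\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,bm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\U}{\mathrm{U}}
\newcommand{\Num}{\mathrm{L}}
\newcommand{\normal}{\mathrm{N}}
\newcommand{\bx}{\bm{x}}
\newcommand{\by}{\bm{y}}
\newcommand{\bz}{\bm{z}}
\newcommand{\bG}{\bm{G}}
\newcommand{\bX}{\bm{X}}
\newcommand{\btheta}{\bm{\theta}}
\newcommand{\bone}{\mathbf{1}}
\DeclareMathOperator*{\E}{\mathbf{E}}
\DeclareMathOperator*{\Prx}{\mathbf{Pr}}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\poly}{poly}
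\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title{Fooling Gaussian PTFs via Approximate Inverses}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a short proof that degree-$d$ polynomial threshold functions over $n$-dimensional Gaussian space have an explicit pseudorandom generator with error $\eps$ and seed length $\poly(d/\eps)\cdot\log n$. This theorem is due to O'Donnell, Servedio, Tan and Kane, and independently to Kelley and Meka. Our proof uses no hybrid argument and no derivative-testing mollifier. It also shows more: $\widetilde O(d^9/\eps^2)$-wise independence alone is enough.

The main tool is an \emph{Approximate Inverse Theorem}, which lets us divide by $1+isp$, for a polynomial $p$ and real $s$, while staying among polynomials of low degree.
\end{abstract}

\section{Introduction}

The subject of this paper is fooling polynomial threshold functions over Gaussian space. We start with the definitions. A \emph{degree-$d$ polynomial threshold function} (PTF) has the form $\sign(p(x))$ for a polynomial $p:\R^n\to\R$ of degree at most $d$. (Any fixed convention for $\sign(0)\in[-1,1]$ will do.) A random vector $\bz$ \emph{$\eps$-fools} degree-$d$ PTFs if for all such $p$,
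\[
  \Bigl|\E[\sign(p(\bz))]-\E_{\bx\sim\normal(0,1)^n}[\sign(p(\bx))]\Bigr|\le\eps .
\]
An \emph{explicit pseudorandom generator} (PRG) with \emph{seed length} $\ell$ is a deterministic algorithm that turns $\ell$ uniform bits into such a $\bz$ in time $\poly(n,d,1/\eps)$. We give a new proof of the following result.

\begin{theorem}[\cite{OSTK21,KM22}]\label{thm:main}
Let $n\ge2$, $d\ge1$ and $0<\eps<1$. Degree-$d$ PTFs over $n$-dimensional Gaussian space are $\eps$-fooled by an explicit PRG whose seed length is $\poly(d/\eps)\cdot\log n$.
\end{theorem}

Our generator simply outputs $k$-wise independent discretized Gaussians. Its analysis also yields the next statement, which to our knowledge is new.

\begin{theorem}\label{thm:moments}
For some $k=O(d^9\log^3(2d/\eps)/\eps^2)$, every random vector whose moments up to degree $k$ agree with those of $\normal(0,1)^n$ $\eps$-fools degree-$d$ PTFs. In particular, $k$-wise independent Gaussians do so.
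\end{theorem}

Beyond textbook facts about Hermite polynomials and $k$-wise independence, the one outside result we rely on is Gaussian hypercontractivity.

\subsection{Prior work}

Meka and Zuckerman~\cite{MZ13} gave the first PRG for PTFs of general degree. Kane~\cite{Kan11b} improved it in the Gaussian setting by analyzing a normalized sum of many independent copies of a $k$-wise independent Gaussian vector. O'Donnell, Servedio and Tan~\cite{OST20} showed that this generator needs only quasipolynomial dependence on $d$. Polynomial dependence followed in the full version of their paper, through an appendix by Kane~\cite{OSTK21}, and in the concurrent work of Kelley and Meka~\cite{KM22}. The Kelley--Meka proof is the simplest we know of, and later papers build on its mollifier~\cite{YZ25,DKLP25}.

Much less was known about a \emph{single} $k$-wise independent vector. Degree two was treated by Diakonikolas, Kane and Nelson~\cite{DKN10}. For general $d$, Kane~\cite{Kan11a} showed that $k=O_d(\eps^{-2^{O(d)}})$ suffices, and Slot, Tiegel and Wiedmer~\cite{STW24} extended this to approximate moment matching. Klivans, Stavropoulos and Vasilyan~\cite{KSV26} obtained a bound polynomial in $d$, but it also grows polynomially with the dimension of the subspace on which $p$ depends. Table~\ref{tab:prior} summarizes the generators.

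\begin{table}[ht]
\centering
\renewcommand{\arraystretch}{1.35}
\begin{tabular}{|c|l|l|}
\hline
Reference & Seed length & Limited independence alone?\\ \hline
\cite{MZ13} & $(d/\eps)^{O(d)}\cdot\log n$ & no\\ \hline
\cite{Kan11a} & $O_d(\eps^{-2^{O(d)}})\cdot\log n$ & yes\\ \hline
\cite{Kan11b} & $2^{O(d)}\poly(1/\eps)\cdot\log n$ & no\\ \hline
\cite{OST20} & $(d/\eps)^{O(\log d)}\cdot\log n$ & no\\ \hline
\cite{OSTK21} & $\poly(d/\eps)\cdot\log n$ & no\\ \hline
\cite{KM22} & $d^{O(1)}\eps^{-2}\log(1/\eps)\cdot\log(n/\eps)$ & no\\ \hline\hline
This paper & $\widetilde O(d^9/\eps^2)\cdot\log n+\widetilde O(d^{18}/\eps^4)$ & yes\\ \hline
\end{tabular}
\caption{Generators for Gaussian PTFs of general degree. Our additive term comes from a crude discretization. We have not tried to optimize any exponent.}
\label{tab:prior}
\end{table}

\subsection{Our key new tool: the Approximate Inverse Theorem}

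Suppose $\bz$ has the same low-degree moments as a Gaussian $\bx$. The distribution of $p(\bz)$ is encoded in the averages of the functions $1/P$, where $P=1+isp$ and $s\ge0$. So we would like to replace $1/P$ by a polynomial. The difficulty is that the replacement must be accurate under $\bz$, about which we know nothing but moments. For reciprocals, the Newton iteration identity
\begin{equation}\label{eq:newton}
  \frac1P-u\,(2-Pu)=\frac{(1-Pu)^2}{P}
\end{equation}
removes this difficulty. Since $|P|\ge1$, the error is bounded \emph{at every point} by the polynomial $|1-Pu|^2$, and this polynomial has the same mean under $\bz$ as under $\bx$. What is left is a question about Gaussians only, and our main tool answers it.

\begin{theorem}[Approximate Inverse Theorem]\label{thm:inverse}
Let $p:\R^n\to\R$ have degree at most $d$ and $\E[p(\bx)^2]=1$, where $\bx\sim\normal(0,1)^n$. Let $s\ge0$, $0<\eta\le1/2$ and $P=1+isp$. Then there is a polynomial $u:\R^n\to\C$ with
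\[
  \E\bigl[|1-P(\bx)u(\bx)|^2\bigr]\le\eta
  \qquad\text{and}\qquad
  \deg u=O\Bigl(\frac{d^6}{\eta^2}\bigl(d\log(d/\eta)+\log(1+s)\bigr)\Bigr).
\]
\end{theorem}

The degree grows only logarithmically with $s$. This matters because $|p|$ can typically be exponentially small in $d$, so we will need exponentially large $s$.

\subsection{Overview of the proof and comparison with earlier ones}

\paragraph{The framework of Kane and Kelley--Meka.}
The known proofs of Theorem~\ref{thm:main} follow~\cite{Kan11b}. In the version of~\cite{KM22}, one first shows that the norms of the derivative tensors of $p$ grow slowly at most points. One then multiplies the PTF by a product of $d$ smooth tests of this property, and replaces the summands of the generator by Gaussians one at a time. Each replacement requires a case analysis on the last failing test, higher-moment bounds for the tensors (passing between the monomial and Hermite bases), and a multivariate Taylor expansion of the mollifier.

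\paragraph{This paper.}
We keep one fact from that framework: near most points, $p$ has small variance relative to its value (Theorem~\ref{thm:local}). To construct $u$, we set $1/P$ to zero at the other points, apply a little noise, and truncate the Hermite expansion. The truncation error decays exponentially with the degree, so all factors of size $\exp(\widetilde O(d))$ are harmless. A one-dimensional integral then takes us from reciprocals to $\sign$.

\paragraph{Sources of the ideas.}
Theorem~\ref{thm:local} is a second-moment form of the local hyperconcentration of~\cite{OSTK21,KM22}, and we claim only its proof. That proof borrows Kane's device of restricting to a random circle~\cite{Kan11b,Kan14}. It also borrows, from Kane's appendix to~\cite{OSTK21} and from~\cite{KM22}, the plan of iterating a one-step relative bound. We iterate the Ornstein--Uhlenbeck generator in place of the gradient, so that only scalar polynomials appear. Approximation by Hermite truncation via noise is standard; see~\cite{KOS08}. Paying for a huge multiplier with an exponentially small spectral tail is familiar from Braverman's work~\cite{Bra10}. The passage from reciprocals to $\sign$ is a form of Stieltjes inversion.

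\section{The high-level structure of our proof}\label{sec:structure}

Random variables are set in boldface, and $\bx,\by$ always denote independent draws from $\normal(0,1)^n$. We write $\|f\|_q=\E[|f(\bx)|^q]^{1/q}$. All constants in $O(\cdot)$ are absolute. A finite seed calls for an approximate version of moment matching.

\begin{definition}
A random vector $\bz\in\R^n$ is an \emph{$(m,\eta)$-design} if for all complex polynomials $f,g$ of degree at most $m$,
\[
  \bigl|\E[f(\bz)g(\bz)]-\E[f(\bx)g(\bx)]\bigr|\le\eta\,\|f\|_2\|g\|_2 .
\]
\end{definition}

Our goal is the following.

\begin{theorem}[Designs fool PTFs]\label{thm:design}
For $d\ge1$ and $0<\eta\le1/2$ there is an $m=O(d^7\log(d/\eta)/\eta^2)$ such that every $(m,\eta)$-design fools degree-$d$ PTFs with error $O(\eta d\log(d/\eta))$.
\end{theorem}

The zero polynomial is trivially fooled, so fix $p$ of degree at most $d$, scaled to have $\|p\|_2=1$. Besides Theorem~\ref{thm:inverse} we need a weak form of the Carbery--Wright inequality~\cite{CW01}. It will come as a by-product of Section~\ref{sec:local}.

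\begin{proposition}[Anticoncentration]\label{prop:anti}
There is a $\delta=(\eta/d)^{O(d)}\le 1$, depending only on $d$ and $\eta$, such that $\Prx[|p(\bx)|<\delta]\le\eta$.
\end{proposition}

Set $S=1/(\eta^2\delta)$, so that $\log S=O(d\log(d/\eta))$. Let $m$ be $d$ plus the degree bound of Theorem~\ref{thm:inverse} at $s=S$; this $m$ has the size promised in Theorem~\ref{thm:design}. Let $\bz$ be an $(m,\eta)$-design, and write
\[
  \mathrm{err}(\psi)=\bigl|\E[\psi(p(\bz))]-\E[\psi(p(\bx))]\bigr|,
  \qquad
  R_s(t)=\frac1{1+ist}=\frac{1-ist}{1+s^2t^2}\quad(t\in\R).
\]

\begin{corollary}[Designs fool reciprocals]\label{cor:recip}
For all $0\le s\le S$ we have $\mathrm{err}(R_s)\le7\eta$.
\end{corollary}

\begin{proof}
Take $P$ and $u$ from Theorem~\ref{thm:inverse} and let $v=1-Pu$. Both $u$ and $v$ have degree at most $m$. By \eqref{eq:newton} and $|P|\ge1$,
\[
  |1/P-u(1+v)|\le|v|^2\qquad\text{everywhere.}
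\]
The right side has mean at most $\eta$ under $\bx$. By the design property for $v$ and $\bar v$, it has mean at most $2\eta$ under $\bz$. Also $\|1+v\|_2\le2$ and $\|u\|_2\le\|Pu\|_2=\|1-v\|_2\le2$, so the two means of $u(1+v)$ differ by at most $4\eta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:design}]
Let $A_s(t)=\arctan(st)$. Then $\partial_sA_s=-\im R_s/s$, and so
\[
  A_S(t)=A_\eta(t)-\int_\eta^S\im R_s(t)\,\frac{ds}{s}.
\]
We have $|A_\eta(t)|\le\eta|t|$, $\E[|p(\bx)|]\le1$ and $\E[|p(\bz)|]\le\sqrt{1+\eta}\le2$. Hence Corollary~\ref{cor:recip} gives
\begin{equation}\label{eq:arctan}
  \mathrm{err}(A_S)\le3\eta+7\eta\ln(S/\eta).
\end{equation}
Next, for every real $t$,
\begin{equation}\label{eq:sign}
  \bigl|\sign(t)-\tfrac2\pi A_S(t)\bigr|\le\eta+\frac{2}{1+(\eta St)^2}=\eta+2\re R_{\eta S}(t).
\end{equation}
Indeed, if $|\eta St|\ge1$ the left side equals $\frac2\pi\arctan(1/(S|t|))\le\eta$. Otherwise the left side is at most $1$ and the right side is at least $1$.

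Since $\eta S\delta=1/\eta$, Proposition~\ref{prop:anti} gives $\E[\re R_{\eta S}(p(\bx))]\le\eta+\eta^2\le2\eta$. Corollary~\ref{cor:recip} then gives $\E[\re R_{\eta S}(p(\bz))]\le9\eta$. So the right side of \eqref{eq:sign} has mean at most $5\eta$ at $t=p(\bx)$, and at most $19\eta$ at $t=p(\bz)$. Combining this with \eqref{eq:arctan},
\[
  \mathrm{err}(\sign)\le27\eta+7\eta\ln(S/\eta)=O(\eta d\log(d/\eta)).\qedhere
\]
\end{proof}

Designs can be generated by routine rounding. We prove the next statement in Appendix~\ref{app:omitted}.

\begin{proposition}\label{prop:seed}
For $m\ge2$ and $0<\eta\le1/2$, an $(m,\eta)$-design with rational coordinates can be generated from $O(m^2\log m+m\log(n/\eta))$ uniform bits in time $\poly(n,m,\log(1/\eta))$.
\end{proposition}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:moments}]
Take $\eta=c\eps/(d\log(2d/\eps))$ for a small constant $c>0$. Theorem~\ref{thm:design} then has error at most $\eps$, with $m=O(d^9\log^3(2d/\eps)/\eps^2)$. Proposition~\ref{prop:seed} gives Theorem~\ref{thm:main}. Any vector with Gaussian moments up to degree $2m$ is an $(m,0)$-design, which gives Theorem~\ref{thm:moments}.
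\end{proof}

Two things are left to prove: Proposition~\ref{prop:anti} (Section~\ref{sec:local}) and Theorem~\ref{thm:inverse} (Section~\ref{sec:inverse}).

\section{Probabilistic preliminaries}

Everything in this section is standard; see \cite[Chs.~9 and~11]{OD14}.

\paragraph{Hermite expansions and noise.}
The normalized Hermite polynomials $h_\alpha(x)=\prod_ih_{\alpha_i}(x_i)$ form an orthonormal basis for Gaussian $L^2$. We write $f^{=j}$ for the projection of $f$ onto the span of those with $|\alpha|=j$. For $0\le\rho\le1$ let $\bx'=\rho\bx+\sqrt{1-\rho^2}\,\by$. The pairs $(\bx,\bx')$ and $(\bx',\bx)$ have the same distribution. The noise operator, and its generator acting on polynomials $g$, are
\[
  \U_\rho f(x)=\E[f(\bx')\mid\bx=x]=\sum_j\rho^jf^{=j}(x),
  \qquad
  \Num g=x\cdot\nabla g-\Delta g=\sum_jj\,g^{=j}.
\]

\paragraph{Hypercontractivity.}
For $q\ge2$, every $f\in L^2$, and every real polynomial $g$ of degree at most $D$,
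\begin{equation}\label{eq:hyper}
  \|\U_{1/\sqrt{q-1}}f\|_q\le\|f\|_2,
  \qquad
  \|g\|_q\le(q-1)^{D/2}\|g\|_2 .
\end{equation}
The first inequality applies to complex $f$ as well, because $|\U_\rho f|\le\U_\rho|f|$. For a real polynomial $Q$ of degree at most $2$, the second gives $\E[Q^4]\le81\E[Q^2]^2$. The Paley--Zygmund inequality for $Q^2$ then yields
\begin{equation}\label{eq:pz}
  \Prx\bigl[|Q(\by)|\ge\tfrac12\|Q\|_2\bigr]\ge\tfrac9{16}\cdot\tfrac1{81}=\tfrac1{144}.
\end{equation}

\section{Local concentration, and the proof of Proposition~\ref{prop:anti}}\label{sec:local}

This section shows that a little noise usually changes a polynomial by a small fraction of its value.

\begin{theorem}[Local concentration]\label{thm:local}
Let $p$ be a nonzero real polynomial of degree at most $d$, let $0<\lambda<1$ and $\rho=1-\lambda$, and define $V(x)=\E[(p(\bx')-p(\bx))^2\mid\bx=x]$. Then
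\[
  \E\bigl[\min\{1,\ V(\bx)/p(\bx)^2\}\bigr]=O(d^3\sqrt\lambda).
\]
\end{theorem}

We first treat infinitesimal noise, and then iterate. In both lemmas, $g$ is any real polynomial of degree at most $D$, where $D\ge1$, and $T>0$ is arbitrary.

\begin{lemma}\label{lem:generator}
$\Prx\bigl[|\Num g(\bx)|>T|g(\bx)|\bigr]=O(D^2/\sqrt T)$.
\end{lemma}

\begin{proof}
Let $\phi(\theta)=g(\bx\cos\theta+\by\sin\theta)$. Then $\phi(0)=g(\bx)$ and
\[
  \phi''(0)=\by^\top\nabla^2g(\bx)\,\by-\bx\cdot\nabla g(\bx).
\]
For fixed $\bx$, this is a polynomial of degree at most $2$ in $\by$. Its mean is $-\Num g(\bx)$, so its $2$-norm is at least $|\Num g(\bx)|$. By \eqref{eq:pz},
\[
  \Prx\bigl[|\Num g(\bx)|>T|g(\bx)|\bigr]\le144\Prx\bigl[|\phi''(0)|>\tfrac T2|\phi(0)|\bigr].
\]
Rotating the pair $(\bx,\by)$ preserves its distribution and shifts the argument of $\phi$. We may therefore replace $0$ on the right by an independent uniform angle $\btheta$. Put $\kappa=3D\sqrt{2/T}$. It now suffices to show, for each fixed outcome of $(\bx,\by)$, that
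\begin{equation}\label{eq:circle}
  \Prx_{\btheta}\bigl[|\phi''(\btheta)|>(3D/\kappa)^2|\phi(\btheta)|\bigr]\le D\kappa .
\end{equation}

We may assume $\kappa\le1$ and $\phi\not\equiv0$. As $\phi$ is a trigonometric polynomial of degree at most $D$, it factors as
\[
  \phi(\theta)=c\,e^{-iD\theta}\prod_{j=1}^{r}(e^{i\theta}-\zeta_j),\qquad r\le2D,\quad c,\zeta_j\in\C .
\]
The event $|e^{i\btheta}-\zeta_j|<\kappa$ forces $\btheta$ to be within $\arcsin\kappa\le\pi\kappa/2$ of $\arg\zeta_j$, so it has probability at most $\kappa/2$. Thus, except with probability $D\kappa$, every factor $e^{i\btheta}-\zeta_j$ has modulus at least $\kappa$. The first two derivatives of these factors have modulus $1$, so in that case the product rule gives
$|\phi''(\btheta)|\le(D+r/\kappa)^2|\phi(\btheta)|\le(3D/\kappa)^2|\phi(\btheta)|$.
This proves \eqref{eq:circle}.
\end{proof}

\begin{lemma}\label{lem:noise}
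Let $0\le\lambda\le1$. Except with probability $O(D^3/\sqrt T)$,
\[
  |\U_{1-\lambda}g(\bx)-g(\bx)|\le|g(\bx)|\sum_{j=1}^D\frac{(\lambda T)^j}{j!}.
\]
\end{lemma}

\begin{proof}
We may assume $T\ge2D$, as otherwise the claim is vacuous. Define $g_0=g$ and $g_{j+1}=(\Num-j)g_j$; these polynomials all have degree at most $D$. Applying the binomial theorem to $(1-\lambda)^a$ on each Hermite level $a\le D$ shows that
\[
  \U_{1-\lambda}g=\sum_{j=0}^D\frac{(-\lambda)^j}{j!}\,g_j .
\]
By Lemma~\ref{lem:generator} and a union bound, except with probability $O(D^3/\sqrt T)$ we have $|\Num g_j(\bx)|\le\frac T2|g_j(\bx)|$ for all $j<D$. Then $|g_{j+1}(\bx)|\le(\frac T2+D)|g_j(\bx)|\le T|g_j(\bx)|$, and so $|g_j(\bx)|\le T^j|g(\bx)|$ for all $j\le D$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:local}]
Expanding the square,
\[
  V=\bigl(\U_\rho(p^2)-p^2\bigr)-2p\,\bigl(\U_\rho p-p\bigr).
\]
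Given $0<a\le1$, apply Lemma~\ref{lem:noise} to both $p^2$ and $p$, with $D=2d$ and $T=a/(6\lambda)$. The sum in the lemma is at most $e^{a/6}-1\le a/3$. Hence $V(\bx)\le a\,p(\bx)^2$ except with probability $O(d^3\sqrt{\lambda/a})$. Integrating this tail bound over $a\in(0,1]$ gives the theorem.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:anti}]
Apply Lemma~\ref{lem:noise} with $g=p^2$, $D=2d$, $\lambda=1$ and $T=Cd^6/\eta^2$, for a large constant $C$. Except with probability $\eta$ we get $1=\U_0(p^2)\le(1+T)^{2d}\,p(\bx)^2$. Take $\delta=(1+T)^{-d}$.
\end{proof}

\section{Approximate inverses: Proof of Theorem~\ref{thm:inverse}}\label{sec:inverse}

Let $\lambda=c\eta^2/d^6$ and $\rho=1-\lambda$. Here $0<c<1$ is a constant small enough that the expectation in Theorem~\ref{thm:local} is at most $\eta/4$. With $V$ as in that theorem, and an integer $k$ to be chosen, define
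\[
  f=\frac{\bone[V\le p^2]}{P},
  \qquad
  F=\U_\rho f,
  \qquad
  u=\sum_{j\le k}F^{=j}.
\]
Note that $|f|\le1$. We show that $\|1-PF\|_2$ and $\|P(F-u)\|_2$ are each at most $\sqrt\eta/2$. The triangle inequality then gives $\|1-Pu\|_2^2\le\eta$.

\paragraph{The smoothed function nearly inverts $P$.}
We have $1-P(\bx)F(\bx)=\E[1-P(\bx)f(\bx')\mid\bx]$. Applying Jensen's inequality and then exchanging $\bx$ with $\bx'$,
\[
  \|1-PF\|_2^2\le\E\bigl[|1-P(\bx')f(\bx)|^2\bigr].
\]
Condition on $\bx$; almost surely $p(\bx)\ne0$. If $V(\bx)>p(\bx)^2$, the quantity inside the expectation is $1$. Otherwise it is
\[
  \frac{|P(\bx)-P(\bx')|^2}{|P(\bx)|^2}
  =\frac{s^2(p(\bx)-p(\bx'))^2}{1+s^2p(\bx)^2}
  \le\frac{(p(\bx)-p(\bx'))^2}{p(\bx)^2},
\]
and the conditional mean of the last expression is $V(\bx)/p(\bx)^2$. Therefore
\[
  \|1-PF\|_2^2\le\E\bigl[\min\{1,\ V(\bx)/p(\bx)^2\}\bigr]\le\eta/4 .
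\]

\paragraph{Truncation costs little.}
Let $r=1+1/\rho$ and $q=2(1+\rho)/\lambda\le4/\lambda$, so that $1/q+1/r=1/2$. We can write $F-u=\U_{\sqrt\rho}\sum_{j>k}\rho^{j/2}f^{=j}$. The two inequalities in \eqref{eq:hyper} give
\[
  \|F-u\|_r\le\Bigl\|\sum_{j>k}\rho^{j/2}f^{=j}\Bigr\|_2\le\rho^{k/2}\|f\|_2\le e^{-\lambda k/2},
  \qquad
  \|P\|_q\le(1+s)(4/\lambda)^{d/2}.
\]
By H\"older's inequality,
\[
  \|P(F-u)\|_2\le(1+s)(4/\lambda)^{d/2}e^{-\lambda k/2}.
\]
This is at most $\sqrt\eta/2$ when $k=\lceil\lambda^{-1}(d\ln(4/\lambda)+2\ln(1+s)+\ln(4/\eta))\rceil$, which is within the degree bound of Theorem~\ref{thm:inverse}. \qed

\appendix
\section{Omitted proof}\label{app:omitted}

\begin{proof}[Proof of Proposition~\ref{prop:seed}]
Let $B=\lceil C(m\log m+\log(n/\eta))\rceil$ for a large constant $C$.

\emph{One coordinate.}
Cut $\R$ into $2^B$ intervals of equal Gaussian measure. Represent each interval by a rational number that lies between $0$ and the interval's endpoint nearest to $0$, and is within $2^{-B}$ of that endpoint. Binary search on the Gaussian distribution function finds such a number in time $\poly(B)$.

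Let $\bG\sim\normal(0,1)$ and let $\bX$ be the representative of its interval. Then $\bX$ lies between $0$ and $\bG$. If $b=O(\sqrt B)$ is the largest finite endpoint, the bounded intervals have total length $2b$, and so
\[
  \E[|\bG-\bX|]\le2^{-B}(2b+1)+\E\bigl[|\bG|\cdot\bone[|\bG|>b]\bigr]=O(2^{-B/2}),
\]
by Cauchy--Schwarz. For $1\le j\le2m$, Cauchy--Schwarz and $|\bG-\bX|\le|\bG|$ then give
\[
  \bigl|\E[\bX^j]-\E[\bG^j]\bigr|
  \le j\E\bigl[|\bG-\bX|\,|\bG|^{j-1}\bigr]
  \le j\sqrt{\E[|\bG-\bX|]\,\E[|\bG|^{2j-1}]}
  \le m^{O(m)}2^{-B/4}.
\]
The coefficients of $h_0,\dots,h_m$ have magnitude at most $m^{O(m)}$. So the symmetric matrix $M=(\E[h_j(\bX)h_l(\bX)])_{0\le j,l\le m}$ satisfies $\|M-I\|_{\mathrm{op}}\le m^{O(m)}2^{-B/4}\le\eta/(2n)$. It follows that the eigenvalues of $M^{\otimes n}$ lie in $[1-\eta,1+\eta]$.

\emph{All coordinates.}
Evaluate a uniformly random polynomial of degree less than $2m$ over $\mathbb{F}_{2^B}$ at $n$ distinct points. This uses $2mB$ bits and produces $2m$-wise independent uniform field elements~\cite{Jof74,ABI86}. Read the $i$th element as the index of an interval, and let $\bz_i$ be that interval's representative.

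If $|\alpha|,|\beta|\le m$, then $h_\alpha h_\beta$ involves at most $2m$ coordinates, so $\E[h_\alpha(\bz)h_\beta(\bz)]=\prod_iM_{\alpha_i\beta_i}$. The matrix of these expectations is thus a principal submatrix of $M^{\otimes n}$, and hence is within $\eta$ of the identity in operator norm. Expanding $f$ and $g$ in the Hermite basis, this says that $\bz$ is an $(m,\eta)$-design.
\end{proof}

\end{document}
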